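# An Eyring–Kramers law for the dynamical $\Phi^4_d$ model with $3\le d<4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sharp small-noise asymptotics of the transition time between the two stable states of the renormalised Allen–Cahn equation on a three-dimensional torus of side $L<2\pi$. The result covers the Laplacian and every subcritical fractional Laplacian, and it is uniform in the mesh of a lattice approximation. The prefactor is a Carleman–Fredholm determinant, which depends on none of the counterterms beyond Wick ordering. The proof expands the effective potential in a background field, with the counterterms written using the generalised Wick map of Berglund, Klose and Tapia. Correlation inequalities then show that a truncation of the resulting series approximates the true effective potential pointwise.

2020 *Mathematics Subject Classification.* 60H17, 60J45, 81T15.

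## 1 Introduction

The stochastic Allen–Cahn equation, or dynamical $\Phi^4_d$ model, is the standard example of metastability in infinite dimension. When the noise is weak, its solution spends long periods near one of the constant states $\pm1$. Large deviations give the exponential order of the time needed to pass from one to the other [19]. The Eyring–Kramers law is the finer statement that identifies the prefactor. It was proved by potential theory for finite-dimensional diffusions in [12]. For the equation in dimension $d=1$, see [4, 9, 3], where the prefactor is a Fredholm determinant.

In dimension $d=2$ this determinant diverges, and the equation has to be renormalised. Berglund, Di Gesù and Weber [8] showed that the two divergences cancel. They obtained the law for $L<2\pi$, uniformly in a spectral cut-off. Tsatsoulis and Weber [28] extended it to the limiting equation with deterministic initial conditions.

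In dimension $d=3$ a second counterterm is needed [22]. A large-deviation principle is known [24], and Barashkov and Laarne [2] computed the equilibrium factor in the transition rate of the associated wave equation. To our knowledge, the Eyring–Kramers law for the parabolic dynamics has remained open; see [7] for background. The obstacle is the lower bound on the capacity. The argument of [8] restricts the Dirichlet form to lines parallel to the constant functions. The variation of the energy along such a line involves $\int{:}\Phi^3{:}$, whose variance diverges with the cut-off when $d\ge3$.

Replacing the Laplacian by a fractional power gives models of effective dimension $3<d<4$, in which the number of counterterms grows without bound as $d\to4$. A priori bounds in this regime were obtained in [14, 17]. Berglund, Klose and Tapia [11], developing [10], showed that BPHZ renormalisation of these models amounts to a substitution in polynomials of two variables $X$ and $Y$. This *Wick map* treats the mass counterterms as cumulants.

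In this work we prove the Eyring–Kramers law for $d=3$ and for all $3<d<4$ (Theorem 2.1). We write the counterterms using the Wick map. One set of cumulants renormalises the saddle, the wells and every field in between, and Polchinski's equation organises the expansion by order and degree without Feynman diagrams. The main new step is Proposition 4.2, which turns this formal expansion into a pointwise estimate. It replaces the usual large-field analysis by a concentration bound and a continuity argument.

Several other ideas are borrowed. We bound coefficients with Polchinski's equation [27], and we work with a truncated solution of it, as in [17, 21]. The use of the Ding–Song–Sun inequality [16] along a flow in the mass is due to Bauerschmidt and Dagallier [6]; see [1] for a recent application. The passage from covariance bounds to Poincaré inequalities follows [5, 15]. The final reduction to two states is close to the resolvent approach of [25].

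Section 2 defines the model and states the results. Section 3 estimates the perturbative expansion in a background field, and Section 4 compares it with the true effective potential. Section 5 carries out Laplace's method for a smoothed version of the Gibbs measure. Section 6 deduces the main result.

## 2 Main result

### 2.1 The dynamical $\Phi^4_d$ model on a lattice

Fix $L\in(0,2\pi)$ and $\alpha\in(\frac32,2]$, and set
$$\rho=\frac3\alpha,\qquad \delta=2-\rho,\qquad n_*=\lfloor1/\delta\rfloor .$$
The usual three-dimensional model is $\alpha=2$. In the convention of [11], the effective dimension is $d=7-2\alpha$.

For even $N$, let $\Lambda=(\frac LN\mathbb Z/L\mathbb Z)^3$. We write $\int f=(L/N)^3\sum_{y\in\Lambda}f(y)$ and $(f,g)=\int fg$. The norm $\|\cdot\|$, gradients, kernels and white noise all refer to this inner product. We put $\bar f=L^{-3}\int f$ and denote by $e_0$ the constant function $L^{-3/2}$.

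Let $A=(-\Delta_\Lambda)^{\alpha/2}$. Its eigenvalues are
$$\lambda_k=\Big(\frac{4N^2}{L^2}\sum_{j=1}^3\sin^2\frac{\pi k_j}{N}\Big)^{\alpha/2}\asymp|k|^\alpha,\qquad k\in\mathbb Z^3\cap(-\tfrac N2,\tfrac N2]^3 .$$
Since $L<2\pi$, there are $N_0$ and $c>0$ such that $\lambda_k\ge1+c$ for $k\neq0$ and $N\ge N_0$. We always assume $N\ge N_0$. For $0<t\le1$, let
$$G_t=(A+t^{-1})^{-1}.$$
We study the equation
$$\dot\varphi=-A\varphi+\varphi-\varphi^3+\big(3\varepsilon G_1(0)-\beta\big)\varphi+\sqrt{2\varepsilon}\,\xi, \tag{2.1}$$
where $\xi$ is space-time white noise and $\beta$ is specified below. The rescaled field $\Phi=\varphi/\sqrt\varepsilon$ is reversible with respect to the probability measure
$$\mu(d\Phi)\propto\exp\big\{-\tfrac12(\Phi,(A-1)\Phi)-\varepsilon X(\Phi)-\beta Y(\Phi)\big\}\,d\Phi,$$
where
$$X(\Phi)=\int\big(\tfrac14\Phi^4-\tfrac32G_1(0)\Phi^2\big),\qquad Y(\Phi)=\tfrac12\int\Phi^2 .$$
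Its Dirichlet form is $\mathcal E(f)=\mu(\|\nabla f\|^2)$.

### 2.2 Counterterms and the Wick map

Let $\sigma_2,\dots,\sigma_{n_*}$ be real numbers depending on $N$, and let $\sigma_p=0$ for $p>n_*$. The Wick map of [11] is the linear map $\mathrm W:\mathbb R[X]\to\mathbb R[X,Y]$ given by
$$\mathrm W(X^n)=B_n(X,-\sigma_2Y,\dots,-\sigma_nY),$$
where $B_n$ is the complete Bell polynomial. The generating function of these polynomials gives
$$\mathrm W(e^{-\varepsilon X})=e^{-\varepsilon X-\beta Y},\qquad \beta=\sum_{p=2}^{n_*}\frac{(-\varepsilon)^p}{p!}\sigma_p .$$

Let $\zeta$ be a centred Gaussian field with covariance $G_t$. The *effective potential* at a background field $\phi$ is
$$V_t(\phi)=-\log\mathbb E\big[\mathrm W(e^{-\varepsilon X})(\phi+\zeta)\big],\qquad V_0=\varepsilon X+\beta Y .$$
Its perturbative coefficients are the polynomials $V_{t,p}$ defined by the identity of formal series
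$$\sum_{p\ge1}\varepsilon^pV_{t,p}(\phi)=-\log\sum_{n\ge0}\frac{(-\varepsilon)^n}{n!}\,\mathbb E\big[\mathrm W(X^n)(\phi+\zeta)\big].$$
Set $m_p(t)=(e_0,\nabla^2V_{t,p}(0)e_0)$. Wick ordering gives $m_1(1)=0$. We call the counterterms *admissible* if
$$\sup_N|m_p(1)|<\infty\qquad\text{for }2\le p\le n_* . \tag{2.2}$$
The number $m_p(1)$ equals $(-1)^p\sigma_p/p!$ plus a function of $\sigma_2,\dots,\sigma_{p-1}$. Hence there is exactly one choice for which all these numbers vanish, namely the BPHZ subtraction at zero momentum. For $\alpha=2$ it gives the familiar counterterm $\beta=6\varepsilon^2\int G_1^3$.

### 2.3 Main result

Fix $b\in(0,1)$, and let $\mathcal A=\{\bar\varphi\le-b\}$ and $\mathcal B=\{\bar\varphi\ge b\}$. Let $\tau$ be the hitting time of $\mathcal B$, and let $\mu_\pm=\mu(\,\cdot\mid\pm\bar\varphi>0)$. The *Eyring–Kramers time* is
$$T=2\pi\Bigg(\prod_k\frac{|\lambda_k-1|}{\lambda_k+2}\;e^{3/(\lambda_k+1)}\Bigg)^{1/2}e^{L^3/(4\varepsilon)} . \tag{2.3}$$
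The factors are $1+O(\lambda_k^{-2})$, and $2\alpha>3$. The product therefore converges, as $N\to\infty$, to the same product over $\mathbb Z^3$ with $\lambda_k=|2\pi k/L|^\alpha$. We write $T_\infty$ for the corresponding time.

**Theorem 2.1 (Eyring–Kramers law).** *Let the counterterms be admissible. The following statements hold as $\varepsilon\to0$, uniformly in even $N\ge N_0$.*

1. *As a function of the initial condition $\varphi$, the ratio $\mathbb E_\varphi[\tau]/T$ tends to $1$ in $\mu_-$-probability.*
2. *For every $\kappa>0$, $\mathbb E_\varphi[e^{-\kappa\tau/T}]$ tends to $1/(1+\kappa)$ in $\mu_-$-probability. In particular, when the process starts from $\mu_-$, the law of $\tau/T$ tends to the exponential law of mean one.*
3. *The capacity $\operatorname{cap}(\mathcal A,\mathcal B)=\inf\{\mathcal E(f):f|_{\mathcal A}=1,\ f|_{\mathcal B}=0\}$ equals $(1+o(1))/(2T)$. When the process starts from the normalised equilibrium measure on $\partial\mathcal A$, the mean of $\tau$ is $(1+o(1))T$.*

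The third statement is the analogue of the two-dimensional theorem of [8]. Since the estimates are uniform, they survive the removal of the cut-off.

**Corollary 2.2.** *For small $\varepsilon$, the laws of the stationary processes $\bar\varphi$ are tight in $C([0,\infty))$ as $N\to\infty$. Choose any limit point for each $\varepsilon$, and condition it on $\bar\varphi(0)<0$. Then $\tau/T_\infty$ converges in law, as $\varepsilon\to0$, to an exponential variable of mean one.*

**Remark 2.3.** For $\alpha=2$, the convergence of lattice dynamics to the singular stochastic PDE is established in [23]; we do not use it. We do not treat a prescribed deterministic initial condition, nor tori with $L\ge2\pi$.

### 2.4 Correlation inequalities

For $m\in\mathbb R$ and $h:\Lambda\to\mathbb R$, let $\langle\cdot\rangle_{m,h}$ be the probability measure proportional to
$$\exp\big\{-\tfrac12(\Phi,(A+m)\Phi)-V_0(\Phi)+(h,\Phi)\big\}\,d\Phi .$$
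Thus $\mu=\langle\cdot\rangle_{-1,0}$. For $\alpha<2$, the off-diagonal part of $-A$ is a positive mixture of the kernels $(-\Delta_\Lambda+m')^{-1}$ with $m'>0$. For all our values of $\alpha$, the interaction is therefore ferromagnetic and reflection positive. We use three known inequalities.

* **(DSS)** For every $h$, one has $0\le\langle\Phi(y);\Phi(y')\rangle_{m,h}\le\langle\Phi(y)\Phi(y')\rangle_{m,0}$. The lower bound is the FKG inequality. The upper bound is from [16], extended to $\Phi^4$ spins in [6].
* **(GD)** If $\bar f=0$, then $\langle e^{(f,\Phi)}\rangle_{m,0}\le e^{(f,A^{-1}f)/2}$. This is Gaussian domination [20].
* **(GHS)** If $h\ge0$, then all third cumulants $\langle\Phi(y);\Phi(y');\Phi(y'')\rangle_{m,h}$ are non-positive [18].

Let $\chi_t=\langle(e_0,\Phi)^2\rangle_{1/t,0}$. By (DSS) and Schur's test, the covariance operator of $\langle\cdot\rangle_{1/t,h}$ has norm at most $\chi_t$, for every $h$. Completing the square gives
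$$\langle e^{(h,\Phi)}\rangle_{1/t,0}=\exp\big\{\tfrac12(h,G_th)-V_t(G_th)+V_t(0)\big\}. \tag{2.4}$$

### 2.5 Structure of the proof

We replace $\Phi$ by a noisy observation of it, whose law $\nu$ has a density expressed through $V_t$. Sections 3 and 4 determine $V_t$ up to $o(1)$ on all the fields that matter, for $t=\varepsilon^{1/20}$. Unlike $\mu$, the measure $\nu$ can then be analysed along lines parallel to the constants. Lemma 4.3 shows that passing from $\mu$ to $\nu$ loses only a factor $1+o(1)$ in the Dirichlet form.

Throughout, $c$ and $C$ are positive constants that do not depend on $N$, $\varepsilon$ or $t$, and all error terms are uniform in $N$.

## 3 The perturbative expansion in a background field

### 3.1 Bounds on the coefficients

Fix $\eta$ and $\gamma$ such that
$$\delta/4<\eta<\delta/2,\qquad 2\eta(n_*+1)>1,\qquad \alpha(1-2\eta)<\gamma<\alpha .$$
Note that $2\eta n_*<1$. For a translation-invariant kernel $J$ in $n$ variables, set
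$$\|J\|_t=\int|J(0,y_2,\dots,y_n)|\,\big(1+t^{-1/\alpha}\operatorname{diam}\{0,y_2,\dots,y_n\}\big)^\gamma\,dy_2\cdots dy_n .$$
This norm decreases with $t$. Write $\mathrm D_yf=f(\cdot+y)+f(\cdot-y)-2f$ and $G_t'=\partial_tG_t=t^{-2}G_t^2$.

**Lemma 3.1.** *For $t\le1$,*
$$\|G_t\|_t\le Ct,\qquad \|\mathrm D_yG_t\|_t\le Ct^{1-\gamma/\alpha}|y|^\gamma,\qquad \sup|G_t'|\le Ct^{-\rho}.$$

*Proof.* The last bound follows from $\sum_k(1+t\lambda_k)^{-2}\le Ct^{-\rho}$.

Let $q_s$ be the heat kernel of the Laplacian on $\frac LN\mathbb Z^3$. It satisfies the standard estimates
$$\int q_s|\cdot|^2=6s,\qquad \int|\mathrm D_yq_s|\le C\min(1,|y|^2/s),\qquad \int|\mathrm D_yq_s|\,|\cdot|^2\le C|y|^2 .$$
Together with Hölder's inequality, they give
$$\int q_s|\cdot|^\gamma\le Cs^{\gamma/2},\qquad \int|\mathrm D_yq_s|\le C|y|^\gamma s^{-\gamma/2},\qquad \int|\mathrm D_yq_s|\,|\cdot|^\gamma\le C|y|^\gamma .$$
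By subordination, $G_t$ is the periodisation of $t\,\mathbb E[q_{t^{2/\alpha}S}]$, where $S>0$ has Laplace transform $(1+\lambda^{\alpha/2})^{-1}$. Since $\gamma<\alpha$, both moments $\mathbb E[S^{\pm\gamma/2}]$ are finite. The first two bounds follow. ∎

The effective potential solves Polchinski's equation
$$\partial_tV_t=\tfrac12\operatorname{Tr}(G_t'\nabla^2V_t)-\tfrac1{2t^2}\|G_t\nabla V_t\|^2 .$$
Comparing powers of $\varepsilon$ gives
$$\partial_tV_{t,p}=\tfrac12\operatorname{Tr}(G_t'\nabla^2V_{t,p})-\tfrac1{2t^2}\sum_{p_1+p_2=p}(G_t\nabla V_{t,p_1},G_t\nabla V_{t,p_2}). \tag{3.1}$$
Hence $V_{t,p}$ is even and has degree at most $2p+2$. We denote by $V^{(n)}_{t,p}$ both its part of degree $n$ and the symmetric kernel of that part. Let
$$e(p,n)=2p\eta+\tfrac12(n-2)(\rho-1).$$

**Proposition 3.2.** *For $t\le1$ and $p\ge1$,*
$$\|V^{(n)}_{t,p}\|_t\le C_p\,t^{e(p,n)-1}\quad(n\ge4),\qquad \|G_t*V^{(2)}_{t,p}\|_t\le C_p\,t^{e(p,2)} .$$

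*Proof.* The kernel $V^{(4)}_{t,1}$ is local and independent of $t$, and $e(1,4)-1=2\eta-\delta<0$. So the claim holds in this case. We proceed by induction, upwards in $p$ and downwards in $n$.

Let $J_s=\partial_sV^{(n)}_{s,p}$. By Lemma 3.1, the first term of (3.1) contributes at most $Cs^{-\rho}s^{e(p,n+2)-1}$ to $\|J_s\|_s$. The second is a sum of terms bounded by $Cs^{-2}s^{e(p_1,n_1)+e(p_2,n_2)}$, with $n_1+n_2=n+2$. Both exponents equal $e(p,n)-2$, so
$$\|J_s\|_s\le Cs^{e(p,n)-2}. \tag{3.2}$$
If $n\ge4$ and $p\ge2$, then $V^{(n)}_{0,p}=0$ and $e(p,n)-1\ge4\eta-\delta>0$. Integrating (3.2) from $0$ to $t$ gives the claim.

Now let $n=2$, and write $\hat J_s=\int J_s$. The kernel $V^{(2)}_{0,p}$ is a multiple of the identity kernel $\delta_0$. Therefore
$$V^{(2)}_{t,p}=\tfrac12m_p(t)\,\delta_0+\int_0^t(J_s-\hat J_s\delta_0)\,ds,\qquad m_p'(s)=2\hat J_s .$$
Since $J_s$ is even, Lemma 3.1 and (3.2) give
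$$\|G_t*(J_s-\hat J_s\delta_0)\|_t\le\tfrac12\int|J_s(y)|\,\|\mathrm D_yG_t\|_t\,dy\le Ct^{1-\gamma/\alpha}s^{\gamma/\alpha+2p\eta-2}.$$
The integral of this over $s\in(0,t)$ is at most $Ct^{2p\eta}$, because $\gamma/\alpha+2\eta>1$.

It remains to show $|m_p(t)|\le Ct^{2p\eta-1}$. For $p\le n_*$ we have $2p\eta<1$, and we integrate (3.2) from $t$ to $1$, using (2.2). For $p>n_*$ we have $2p\eta>1$ and $m_p(0)=0$, and we integrate from $0$ to $t$. ∎

Define the radius
$$r_t=\varepsilon^{-1/2}\,t^{-(\rho-1+\eta)/2},$$
and give $V^{(n)}_{t,p}$ the *loop order* $\ell=p+1-n/2\ge0$. For $\varepsilon\le1$ and $\|\phi\|_\infty\le8r_t$, Proposition 3.2 implies
$$\varepsilon^p\|G_t\nabla V^{(n)}_{t,p}(\phi)\|_\infty\le C_p\,\varepsilon^\ell t^{p\eta}\|\phi\|_\infty\qquad(n\ge2), \tag{3.3}$$
$$\varepsilon^p|V^{(n)}_{t,p}(\phi)|\le C_p\,\varepsilon^\ell t^{p\eta-1}\|\phi\|_\infty^2\qquad(n\ge4). \tag{3.4}$$

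Fix an integer $K\ge24/\eta$, and set $\tilde V_t=\sum_{p=1}^K\varepsilon^pV_{t,p}$. Since $K\ge n_*$, we have $\tilde V_0=V_0$. By (3.1),
$$\partial_t\tilde V_t=\tfrac12\operatorname{Tr}(G_t'\nabla^2\tilde V_t)-\tfrac1{2t^2}\|G_t\nabla\tilde V_t\|^2+E_t, \tag{3.5}$$
where $E_t$ collects the bilinear terms with $p_1+p_2>K$. By (3.3), $|E_s(\phi)|\le C\varepsilon^{-1}s^{K\eta-\rho-1}$ when $\|\phi\|_\infty\le8r_s$. Consequently
$$\int_0^t\sup_{\|\phi\|_\infty\le8r_s}|E_s(\phi)|\,ds\le Ct^2\qquad\text{for }t\le\varepsilon^{1/20}. \tag{3.6}$$

### 3.2 Loop expansion

The fields relevant to a transition have the form $\phi=\psi/\sqrt\varepsilon$ with $\psi$ of order one. On them, a term of loop order $\ell$ carries the factor $\varepsilon^{\ell-1}$. The cumulant $\sigma_pY$ has loop order $p$, so it cannot affect the terms with $\ell\le1$. We now identify these terms.

Let $w=w(\psi)$ solve $w=\psi-G_tw^3$. For real $\psi$, it is the minimiser in
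$$\mathcal S_0(\psi)=\min_w\Big[\tfrac12\big(w-\psi,G_t^{-1}(w-\psi)\big)+\tfrac14\int w^4\Big].$$
In particular, $\mathcal S_0$ is convex. We also set
$$\mathcal S_1(\psi)=\tfrac12\log\det(1+3G_tw^2)-\tfrac32G_1(0)\int w^2 .$$

**Lemma 3.3.** *The functions $\mathcal S_0$ and $\mathcal S_1$ are holomorphic and bounded by $Ct^{-2}$ on the complex ball $\|\psi\|_\infty\le ct^{-1/2}$. For $t=\varepsilon^{1/20}$ small and $\|\phi\|_\infty\le r_t$, one has, with $\psi=\sqrt\varepsilon\phi$,*
$$\tilde V_t(\phi)-\tilde V_t(0)=\varepsilon^{-1}\mathcal S_0(\psi)+\mathcal S_1(\psi)+\tfrac12(\phi,\Sigma\phi)+O(t^2).$$
*Here $\Sigma$ is a Fourier multiplier with $|\Sigma_k|\le C\varepsilon^2(\lambda_k+t^{-1})$.*

*Proof.* The operator $G_t$ has norm $t$ on $L^\infty$. On the complex ball, the equation for $w$ is therefore a contraction, and $\|w\|_\infty\le2\|\psi\|_\infty$. This bounds $\mathcal S_0=\frac12(w^3,G_tw^3)+\frac14\int w^4$.

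Next, expand the logarithm in $\mathcal S_1$. The first-order term combines with the Wick constant to give $\frac32(G_t(0)-G_1(0))\int w^2$, and $|G_t(0)-G_1(0)|\le Ct^{1-\rho}$ by Lemma 3.1. The other terms add up to at most $C\|w\|_\infty^4\operatorname{Tr}G_t^2\le Ct^{-\rho}$. This bounds $\mathcal S_1$.

At fixed $N$ and $t$, Laplace's method gives
$$V_t(\psi/\sqrt\varepsilon)=\varepsilon^{-1}\mathcal S_0(\psi)+\mathcal S_1(\psi)+O(\varepsilon),$$
and this expansion may be differentiated in $\psi$. So the terms of $\tilde V_t$ with $\ell=0$ and $\ell=1$ are the Taylor polynomials of $\varepsilon^{-1}\mathcal S_0$ and $\mathcal S_1$, of degrees $2K+2$ and $2K$. Since $\|\psi\|_\infty\le t^{-1/2+\eta/2}$, Cauchy's estimate bounds the Taylor remainders by $C\varepsilon^{-1}t^{K\eta-2}\le Ct^2$.

By (3.4), the terms with $\ell\ge2$ and $n\ge4$ are $O(\varepsilon t^{-2})$. The terms with $\ell\ge2$ and $n=2$ define $\Sigma$, and Proposition 3.2 gives the bound on $\Sigma_k$. ∎

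## 4 Beyond perturbation theory

### 4.1 A maximal inequality

We say that a random variable $Z$ has *variance proxy* $v$ if $\mathbb E[e^{\theta Z}]\le e^{\theta^2v/2}$ for all real $\theta$.

**Lemma 4.1.** *Let $s\le1$, and let $Z$ be a continuous process indexed by $[s/2,s]\times\Lambda$ or by $\Lambda$. Suppose that its values have variance proxy $Cs^{1-\rho}$, and that its increments have variance proxy $Cs^{-C}\operatorname{dist}^c$. Then*
$$\mathbb P(\sup|Z|>r)\le C\exp(-c\,r^2s^{\rho-1})\qquad\text{for }r\ge\tfrac12s^{-(\rho-1+\eta)/2}.$$

*Proof.* Take a net whose mesh is a large power of $s$. By Dudley's inequality, the oscillation of $Z$ on each cell exceeds $r/2$ with probability at most $Ce^{-cr^2}$. Now use a union bound over the net. Its cardinality is a power of $1/s$, which is absorbed because $r^2s^{\rho-1}\ge\frac14s^{-\eta}$. ∎

To check the hypotheses we use the bounds
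$$\sum_k\frac1{(1+s\lambda_k)(1+\lambda_k)}\le Cs^{1-\rho},\qquad \sum_k\frac{|k|^c}{(1+\lambda_k)^2}\le C, \tag{4.1}$$
valid for small $c>0$. They show that the lemma applies to any field $Z$ on $\Lambda$ for which $(f,Z)$ has variance proxy $C(f,(1+sA)^{-1}(1+A)^{-1}f)$ for all $f$.

### 4.2 Comparison with the effective potential

**Proposition 4.2.** *For small $\varepsilon$ and all $0<t\le\varepsilon^{1/20}$,*
$$\sup_{\|\phi\|_\infty\le r_t}|V_t(\phi)-\tilde V_t(\phi)|\le Ct^2,\qquad \chi_t\le t(1+Ct^\eta).$$

*Proof.* We first prove both bounds under the assumption $\chi_t\le1$. Fix $\phi$ with $\|\phi\|_\infty\le r_t$, and put $R=V_t(\phi)-\tilde V_t(\phi)$.

*Step 1: three measures on paths.* Let $s$ decrease from $t$ to $0$. Under $\mathbb P^0$, let $\phi_s=\phi+\zeta_s$, where $\zeta$ is a continuous centred Gaussian process with independent increments and $\operatorname{Cov}\zeta_s=G_t-G_s$. Define the probability measure
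$$\mathbb P=e^{V_t(\phi)-V_0(\phi_0)}\,\mathbb P^0 .$$
Let $\tilde{\mathbb P}$ be the law of the solution of
$$\phi_s=\phi-\int_s^tG_v'\nabla\tilde V_v(\phi_v)\,dv+\zeta_s,$$
killed if it explodes or if $\|\phi_s\|_\infty$ reaches $8r_s$. We consider the following sets of continuous paths on $[0,t]$:
$$\mathcal G=\{\|\phi_s\|_\infty<8r_s\text{ for all }s>0\},\qquad \mathcal G'=\{\|\phi_s\|_\infty\le3r_s\text{ for all }s>0\}.$$
At fixed $N$, all coefficients are smooth up to $s=0$. Girsanov's theorem, applied after localisation, and Itô's formula together with (3.5) give, on $\mathcal G$,
$$\frac{d\tilde{\mathbb P}}{d\mathbb P^0}=\exp\Big\{\tilde V_t(\phi)-V_0(\phi_0)-\int_0^tE_s(\phi_s)\,ds\Big\}.$$
By (3.6), it follows that
$$\mathbb P(\mathcal H)=e^{R+O(t^2)}\,\tilde{\mathbb P}(\mathcal H)\qquad\text{for every event }\mathcal H\subset\mathcal G. \tag{4.2}$$

*Step 2: the truncated process stays small.* We have $G_t-G_s\le(1+sA)^{-1}(1+A)^{-1}$, and Lemma 3.1 controls the increments of $\zeta$ in $s$. Apply Lemma 4.1 on the dyadic intervals of $(0,t]$. With probability at least $1-Ct^2$, this gives $\|\zeta_s\|_\infty\le r_s$ for all $s$.

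By (3.3), the drift is bounded by $Cv^{\eta-1}\|\phi_v\|_\infty$ until the process is killed. Hence
$$\sup_{v\in[s,t]}\|\ph_v\|_\infty\le(1-Ct^\eta)^{-1}\Big(\|\phi\|_\infty+\sup_{v\in[s,t]}\|\zeta_v\|_\infty\Big).$$
This excludes explosion, and shows that $\tilde{\mathbb P}(\mathcal G')\ge1-Ct^2$.

*Step 3: the true process is concentrated.* Under $\mathbb P$, the endpoint $\Phi=\phi_0$ has law $\langle\cdot\rangle_{1/t,h}$ with $h=G_t^{-1}\phi$. Given $\Phi$, the path is a Gaussian bridge:
$$\phi_s=\phi+(s^{-1}-t^{-1})G_s(\Phi-\phi)+b_s . \tag{4.3}$$
Here $b$ is centred Gaussian and independent of $\Phi$. Its linear functionals have no larger variance than those of $\zeta$.

Let $S$ be the covariance of $\langle\cdot\rangle_{1/t,0}$. The inequality (DSS) holds in every external field. It therefore bounds the second derivative of $\theta\mapsto\log\mathbb E[e^{\theta(f,\Phi)}]$, so that $(f,\Phi-\mathbb E\Phi)$ has variance proxy $(|f|,S|f|)$. Moreover, (GD) and $\chi_t\le1$ give $S\le C(1+A)^{-1}$.

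Take $f=(s^{-1}-t^{-1})G_s(y-\cdot)$. This function is non-negative, so its proxy is at most $Cs^{1-\rho}$ by (4.1). For differences $f$ of two such functions we use $(|f|,S|f|)\le C\|f\|^2$ and the second bound in (4.1). Lemma 4.1 now yields
$$\mathbb P\big(\|\phi_s-\mathbb E\phi_s\|_\infty\le r_s\text{ for all }s\big)\ge1-Ct^2. \tag{4.4}$$

*Step 4: continuity in $\phi$.* Let
$$a(\phi)=\sup_s\|\mathbb E\phi_s\|_\infty/r_s ,$$
with the expectation taken under $\mathbb P$. By (4.3), $a$ is continuous. By symmetry, $a(0)=0$.

Suppose that $a(\phi)\le6$. Then (4.4) gives $\mathbb P(\mathcal G)\ge1-Ct^2$. Step 2 and (4.2) now imply $|R|\le Ct^2$, and then $\mathbb P(\mathcal G')\ge\frac12$. Thus $\mathcal G'$ meets the event in (4.4), which forces $a(\phi)\le4$.

So $a$ takes no value in $(4,6]$ on the ball $\|\phi\|_\infty\le r_t$. Since the ball is connected, $a\le4$ on all of it. This proves the first bound.

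*Step 5: continuity in $t$.* By (3.3), $|\tilde V_t(te_0)-\tilde V_t(0)|\le Ct^{1+\eta}$. Using symmetry, (2.4) and the first bound, we obtain
$$1+\tfrac12\chi_t\le\langle e^{(e_0,\Phi)}\rangle_{1/t,0}\le\exp\big\{\tfrac t2+Ct^{1+\eta}\big\}.$$
This is the second bound. In particular, $\chi_t\le1$ implies $\chi_t\le\frac12$. At fixed $N$ and $\varepsilon$, the function $\chi_t$ is continuous and tends to $0$ with $t$. The assumption $\chi_t\le1$ therefore holds for all $t\le\varepsilon^{1/20}$. ∎

### 4.3 A Poincaré inequality in an arbitrary field

Write $\mu_\phi=\langle\cdot\rangle_{1/t,G_t^{-1}\phi}$.

**Lemma 4.3.** *Let $\varepsilon$ be small and $t\le\varepsilon^{1/20}$. Let $f\in H^1(\mu)$ be bounded, and set $F(\phi)=\mu_\phi(f)$. Then, for every $\phi$,*
$$\operatorname{Var}_{\mu_\phi}(f)\le t\,e^{Ct^\eta}\mu_\phi(\|\nabla f\|^2),\qquad \|G_t\nabla F(\phi)\|^2\le t^2e^{Ct^\eta}\mu_\phi(\|\nabla f\|^2).$$

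*Proof.* We use stochastic localisation [5, 15]. Let $\Phi$ have law $\mu_\phi$, and observe $v\Phi+\mathsf B_v$, where $\mathsf B$ is an independent Brownian motion. The conditional law of $\Phi$ at time $v$ has the form $\langle\cdot\rangle_{1/s,h}$, with $s^{-1}=t^{-1}+v$. The conditional mean of $f$ is a martingale whose quadratic variation has rate $\|\operatorname{Cov}_v(f,\Phi)\|^2\le\chi_s\operatorname{Var}_v(f)$. Hence
$$\frac d{dv}\mathbb E\operatorname{Var}_v(f)\ge-\chi_s\,\mathbb E\operatorname{Var}_v(f).$$
By Proposition 4.2, $\int_s^t\chi_{s'}s'^{-2}\,ds'\le\log(t/s)+Ct^\eta$. Therefore
$$\operatorname{Var}_{\mu_\phi}(f)\le\frac ts\,e^{Ct^\eta}\,\mathbb E\operatorname{Var}_v(f).$$
For small $s$, the conditional law is uniformly log-concave with constant $s^{-1}-C_{N,\varepsilon}$. The Brascamp–Lieb inequality [13] bounds the last expectation by $(s^{-1}-C_{N,\varepsilon})^{-1}\mu_\phi(\|\nabla f\|^2)$. Letting $s\to0$ gives the first claim.

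For the second, note that $G_t\nabla F=\operatorname{Cov}_{\mu_\phi}(f,\Phi)$, whose squared norm is at most $\chi_t\operatorname{Var}_{\mu_\phi}(f)$. ∎

## 5 The smoothed measure

From now on, $t=\varepsilon^{1/20}$ and $u=1+t^{-1}$. Let $\Phi$ have law $\mu$, let $\xi'$ be an independent spatial white noise, and set
$$\phi=uG_t(\Phi+u^{-1/2}\xi'). \tag{5.1}$$
Completing the square shows that the conditional law of $\Phi$ given $\phi$ is $\mu_\phi$. It also shows that $\phi$ has law
$$\nu(d\phi)\propto e^{-\frac12(\phi,Q\phi)-V_t(\phi)}\,d\phi,\qquad Q=u^{-1}G_t^{-1}(A-1).$$
We write $\phi=ze_0+\phi_\perp$, where $\phi_\perp$ has mean zero, and we put $x=\sqrt\varepsilon\,\bar\phi$. Thus $z^2=L^3x^2/\varepsilon$. Let $\Omega=\{\|\phi\|_\infty\le r_t\}$.

### 5.1 Large fields

**Lemma 5.1.** *For small $\varepsilon$, one has $\mu(e^{\pm\varepsilon^{-1/2}\int\Phi})\le e^{3L^3/\varepsilon}$. Moreover, $\nu(\Omega^c)=o(1/T)$.*

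*Proof.* For a constant field $h\ge0$, let $M(m,h)=\langle\Phi(0)\rangle_{m,h}$. By (GHS), $M$ is concave in $h$, and
$$-\partial_mM=\tfrac12\int\langle\Phi(0);\Phi(y)^2\rangle_{m,h}\,dy\le M\,\partial_hM .$$
Put $h_0=\varepsilon^{-1/2}$ and $M_0=M(-1,h_0)$. The function $g(v)=M(-1+v,h_0+vM_0)$ satisfies $g(0)=M_0$ and $g'\ge(M_0-g)\partial_hM$. Hence $g\ge M_0$, and at $v=u$ this reads
$$M_0\le M(t^{-1},h_0+uM_0).$$

Suppose that $M_0\ge3h_0$, and let $h_1=(1+3u)h_0$. The ratio $M(t^{-1},h)/h$ decreases with $h$, so $M(t^{-1},h_1)\ge3h_0$. On the other hand, concavity and (2.4) give
$$\tfrac12h_1M(t^{-1},h_1)\le\int_0^{h_1}M(t^{-1},h)\,dh=\tfrac12th_1^2-L^{-3}\big(V_t(th_1)-V_t(0)\big).$$
Here $th_1=(3+4t)h_0$. By Proposition 4.2 and Lemma 3.3, the last term equals $\varepsilon^{-1}(\frac{81}4+o(1))$. We obtain
$$M(t^{-1},h_1)\le h_0\big(3+4t-\tfrac{27}2t+o(t)\big)<3h_0,$$
a contradiction. Thus $M_0<3h_0$. Since $\log\mu(e^{h_0\int\Phi})\le L^3h_0M_0$, the first claim follows.

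By Markov's inequality and (5.1), we deduce $\nu(|\bar\phi|>r_t/2)\le\exp(-c\,\varepsilon^{-1}t^{-\eta/2})$. By (GD), the variable $(f,\phi_\perp)$ has variance proxy $(f,u^2G_t^2(A^{-1}+u^{-1})f)$ for $\bar f=0$. Lemma 4.1 then gives $\nu(\|\phi_\perp\|_\infty>r_t/2)\le C\exp(-c\,\varepsilon^{-1}t^{-\eta})$. Both bounds are $o(1/T)$. ∎

### 5.2 Laplace asymptotics

For a constant field $x$, the minimiser $w$ is the constant determined by $x=w+tw^3$. Define
$$U(x)=L^{-3}\mathcal S_0(x)-\frac{x^2}{2(1+t)},\qquad\text{so that}\qquad U'(x)=\frac{w^3-w}{1+t}.$$
The function $U$ has a local maximum $U(0)=0$. Its minima are at $\pm x_*$, where $x_*=1+t$, and $U(\pm x_*)=-\frac14$ exactly. As $t\to0$, $U$ converges to $\frac14x^4-\frac12x^2$, locally uniformly with all derivatives. Let $z_*$ be the value of $z$ corresponding to $x_*$.

The Hessian of $\mathcal S_0$ at the constant field $x$ is $H_x=3w^2(1+3w^2G_t)^{-1}$. On non-zero modes, a direct computation gives
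$$\frac{Q+H_x}{Q}=\frac{A-1+3w^2}{A-1}\cdot\frac1{1+3w^2G_t}. \tag{5.2}$$
For $k\ne0$ and $|x|\le3$, we also have
$$0\le\frac{(H_x)_k}{Q_k}\le\frac C{\lambda_k},\qquad \frac{|\Sigma_k|}{Q_k}\le\frac{C\varepsilon^2u}{\lambda_k}. \tag{5.3}$$
Let $\gamma_0$ and $\gamma_1$ be the centred Gaussian probability measures on mean-zero fields with inverse covariances $Q+\Sigma$ and $Q+\Sigma+H_{x_*}$. By Lemma 4.1,
$$\gamma_i(\|\phi_\perp\|_\infty>t^{-2})\le Ce^{-ct^{-3}},\qquad i=0,1. \tag{5.4}$$
Finally, set
$$\mathcal D(w)=e^{3w^2/2}\prod_{k\ne0}\Big(\frac{\lambda_k-1}{\lambda_k-1+3w^2}\Big)^{1/2}e^{3w^2/(2(\lambda_k+1))}.$$
On $|w|\le3$, the functions $\log\mathcal D$ are bounded and equicontinuous, uniformly in $N$. We have $\mathcal D(0)=1$ and $T=\sqrt2\,\pi\,\mathcal D(1)\,e^{L^3/(4\varepsilon)}$.

**Proposition 5.2.** *There is a constant $\mathcal Z$, with $\sqrt{2\pi}\,\mathcal Z=(2+o(1))T$, such that the following hold.*

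1. *On the set $\{|x|\le3,\ \|\phi_\perp\|_\infty\le t^{-2}\}$,*
$$\frac{d\nu}{dz\,d\gamma_0}=\frac{1+o(1)}{\mathcal Z}\exp\Big\{-\frac{L^3}\varepsilon U(x)-\mathcal S_1(x)-\tfrac12(\phi_\perp,H_x\phi_\perp)\Big\}. \tag{5.5}$$
2. *For $|x|\le3$, the density of $z$ under the restriction of $\nu$ to $\Omega$ is $(1+o(1))\mathcal Z^{-1}\mathcal D(w)e^{-L^3U(x)/\varepsilon}$.*
3. *Let $\Omega_\pm=\{|z\mp z_*|\le t^{-1/4},\ \|\phi_\perp\|_\infty\le t^{-2}\}$ and $\Gamma_\pm=\mathcal N(\pm z_*,\frac12)\otimes\gamma_1$. Then $\Gamma_\pm(\Omega_\pm)\to1$, and $d\nu/d\Gamma_\pm=\frac12+o(1)$ on $\Omega_\pm$.*

*Proof.* On $\Omega$ we have $|\Sigma_0|z^2\le C\varepsilon t^{-2}$. Proposition 4.2 and Lemma 3.3 therefore give, for some constant $\mathcal Z$ and with $\psi=x+\sqrt\varepsilon\phi_\perp$,
$$\frac{d\nu}{dz\,d\gamma_0}=\frac{1+o(1)}{\mathcal Z}\exp\Big\{\frac{z^2}{2(1+t)}-\varepsilon^{-1}\mathcal S_0(\psi)-\mathcal S_1(\psi)\Big\}\qquad\text{on }\Omega. \tag{5.6}$$
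On the set in the first claim, we expand $\mathcal S_0$ to second order and $\mathcal S_1$ to order zero around $x$. The linear term vanishes because $\phi_\perp$ has mean zero. By Cauchy's estimate, the errors are at most $C\varepsilon^{1/2}t^{-8}=Ct^2$. This proves (5.5).

The function $\mathcal S_0$ is convex and translation invariant, so $\mathcal S_0(\psi)\ge\mathcal S_0(x)$. On all of $\Omega$, the density (5.6) is thus at most
$$\mathcal Z^{-1}\exp\{-L^3U(x)/\varepsilon+Ct^{-2}\}. \tag{5.7}$$
By (5.4), the fields with $\|\phi_\perp\|_\infty>t^{-2}$ are negligible at each value of $z$. Integrating (5.5) over $\phi_\perp$ then produces the factor
$$e^{-\mathcal S_1(x)}\prod_{k\neq0}\Big(1+\frac{(H_x)_k}{Q_k+\Sigma_k}\Big)^{-1/2}.$$
By (5.3), removing $\Sigma$ changes the logarithm of this product by at most $C\varepsilon^2u\sum_{k\ne0}\lambda_k^{-2}=o(1)$. By (5.2), what remains equals $(1+3tw^2)^{-1/2}\mathcal D(w)$. This proves the second claim.

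For $|x|>3$ we have $U(x)\ge1$, so this region is negligible by (5.7). The complement of $\Omega$ is negligible by Lemma 5.1. Since $U''(\pm x_*)=2+O(t)$, Laplace's method in the single variable $z$ gives
$$\mathcal Z=(1+o(1))\,2\sqrt\pi\,\mathcal D(1)\,e^{L^3/(4\varepsilon)},$$
which is the stated value.

On $\Omega_\pm$ we have $|x\mp x_*|\le C\varepsilon^{1/2}t^{-1/4}$. Replacing $x$ by $\pm x_*$ in the last two terms of the exponent in (5.5) therefore costs $o(1)$. The first term equals $L^3/(4\varepsilon)-(z\mp z_*)^2+o(1)$. Together with (5.4), this gives the third claim. ∎

By (5.1),
$$z=(1+t)\big((e_0,\Phi)+u^{-1/2}(e_0,\xi')\big). \tag{5.8}$$
The third claim thus implies that $\bar\varphi\to\pm1$ in $\mu_\pm$-probability. It also implies that the events $\{\phi\in\Omega_\pm\}$ and $\{\pm\bar\varphi>0\}$ differ by an event of probability $o(1)$.

## 6 Transition times

### 6.1 Reduction to two states

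**Proposition 6.1.** *Consider any sequence of pairs $(\varepsilon,N)$ with $\varepsilon\to0$.*

1. *There are functions $0\le\Psi\le1$, equal to $0$ on $\mathcal A$ and to $1$ on $\mathcal B$, such that $T\mathcal E(\Psi)\le\frac12+o(1)$.*
2. *Let $f\in H^1(\mu)$ be uniformly bounded functions with $T\mathcal E(f)\le C$, and set $f_\pm=\mu_\pm(f)$. Then*
$$\mu_\pm(|f-f_\pm|)\to0,\qquad T\mathcal E(f)\ge\tfrac12(f_+-f_-)^2-o(1).$$

*Proof.* For the first claim, fix $R>0$. Let $Z=(e_0,\Phi)$ and $I_R=\int_{-R}^Re^{-v^2/2}dv$. Let $\Psi$ be the function of $Z$ that vanishes for $Z\le-R$ and has derivative $I_R^{-1}e^{-Z^2/2}1_{|Z|\le R}$.

The event $|u^{-1/2}(e_0,\xi')|\le t^{1/4}$ is independent of $\Phi$ and has probability $1-o(1)$. On it, (5.8) gives $z=Z+o(1)$ when $|Z|\le R$. By Lemma 5.1 and Proposition 5.2,
$$\mathcal E(\Psi)\le\frac{1+o(1)}{I_R^2}\,\nu\big(e^{-z^2};\,|z|\le R+1\big)\le(1+o(1))\frac{\sqrt{2\pi}}{I_R^2\,\mathcal Z}.$$
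Letting $R\to\infty$ slowly gives $\mathcal E(\Psi)\le(1+o(1))/(2T)$.

For the second claim, let $F(\phi)=\mu_\phi(f)$. Averaging Lemma 4.3 over $\nu$, and using $G_te_0=te_0$, we obtain
$$\mathbb E\big[(f(\Phi)-F(\phi))^2\big]\to0,\qquad \nu\big((\partial_zF)^2\big)\le t^{-2}\nu\big(\|G_t\nabla F\|^2\big)\le(1+o(1))\,\mathcal E(f). \tag{6.1}$$

The sets $\Omega_\pm$ are convex, and the covariance of $\Gamma_\pm$ is at most $Ct^{-2}G_t^2$. We apply the Brascamp–Lieb inequality to $\Gamma_\pm$ conditioned on $\Omega_\pm$. By (6.1) and Proposition 5.2, the variance of $F$ under this measure is at most $C\mathcal E(f)$, which tends to zero. So there are constants $F_\pm$ such that $F-F_\pm\to0$ in $\Gamma_\pm$-probability. By (6.1) and the remark following (5.8), $\mu_\pm(|f-F_\pm|)\to0$. In particular, $F_\pm=f_\pm+o(1)$.

It remains to bound the energy from below. Fix $\phi_\perp$ with $\|\phi_\perp\|_\infty\le t^{-2}$, and let $\varrho(z)$ be the density (5.5) on the line through $\phi_\perp$. For $|z|\le z_*+1$, we have $L^3U(x)/\varepsilon\le-cz^2$. Since $\mathcal S_1$ is even and vanishes at $0$, Lemma 3.3 gives
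$$|\mathcal S_1(x)|+(\phi_\perp,H_x\phi_\perp)\le Cx^2t^{-4}\le C\varepsilon t^{-4}z^2 .$$
Also $L^3U(x)/\varepsilon\to-z^2/2$ for fixed $z$. By dominated convergence, uniformly in $\phi_\perp$,
$$\int_{-z_*-1}^{z_*+1}\frac{dz}{\varrho(z)}=(1+o(1))\sqrt{2\pi}\,\mathcal Z=(2+o(1))\,T .$$
For $|v|\le1$, the Cauchy–Schwarz inequality now yields
$$\int_{-z_*-1}^{z_*+1}(\partial_zF)^2\varrho\,dz\ge\frac{\big(F(z_*+v,\phi_\perp)-F(-z_*+v,\phi_\perp)\big)^2}{(2+o(1))\,T}. \tag{6.2}$$

We average (6.2) over $v\in[-1,1]$ and over $\gamma_0$. We know that $F(\pm z_*+v,\phi_\perp)-F_\pm$ tends to zero in probability under $dv\otimes\gamma_1$. By (5.3), the relative entropy of $\gamma_0$ with respect to $\gamma_1$ is at most $C\sum_{k\neq0}\lambda_k^{-2}\le C$. The same convergence therefore holds under $dv\otimes\gamma_0$. Using (5.4), we conclude that
$$T\,\nu\big((\partial_zF)^2\big)\ge\tfrac12(F_+-F_-)^2-o(1),$$
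and (6.1) completes the proof. ∎

### 6.2 Proof of Theorem 2.1

It is enough to argue along an arbitrary sequence $(\varepsilon,N)$ with $\varepsilon\to0$. Recall that $\mu_-(\mathcal A)\to1$ and $\mu_+(\mathcal B)\to1$.

*Third statement.* The capacity equals $\mathcal E(f)$, where $f$ is the probability of reaching $\mathcal A$ before $\mathcal B$. The test function $1-\Psi$ gives $T\mathcal E(f)\le\frac12+o(1)$. Since $f_-\to1$ and $f_+\to0$, Proposition 6.1 gives the matching lower bound.

The mean of $\tau$ under the normalised equilibrium measure is $\mu(f)/\operatorname{cap}(\mathcal A,\mathcal B)$; see [12]. The symmetry $\Phi\mapsto-\Phi$ gives $\mu(f)=\frac12$, so this mean is $(1+o(1))T$.

*Second statement.* The function $f_\kappa(\varphi)=\mathbb E_\varphi[e^{-\kappa\tau/T}]$ minimises $T\mathcal E(f)+\kappa\mu(f^2)$ among the functions equal to $1$ on $\mathcal B$. Let
$$j(a)=\tfrac12(1-a)^2+\tfrac\kappa2(1+a^2).$$
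The test functions $a+(1-a)\Psi$ show that the minimum is at most $\min j+o(1)$. By Proposition 6.1, it is at least $j(\mu_-(f_\kappa))-o(1)$. Since $j$ is strictly convex with minimiser $1/(1+\kappa)$, we get $\mu_-(f_\kappa)\to1/(1+\kappa)$. The first conclusion of Proposition 6.1(2) turns this into convergence in $\mu_-$-probability.

*First statement.* Let $q(\varphi)=\mathbb E_\varphi[\tau]/T$. We have $q\ge(1-f_\kappa)/\kappa$. Letting $\kappa\to0$ after $\varepsilon\to0$ shows that $q\ge1-o(1)$ in $\mu_-$-probability.

At fixed $N$ and $\varepsilon$, the measure $\mu$ has a spectral gap, so $q\in H^1(\mu)$. It satisfies $T\mathcal E(q,f)=\mu(f)$ for every $f\in H^1(\mu)$ that vanishes on $\mathcal B$. Taking $f=\min(q,2)$ gives $T\mathcal E(f)=\mu(f)\le2$. Proposition 6.1 applies, and $f_+\to0$. Hence
$$\tfrac12f_-^2\le\tfrac12f_-+o(1),$$
so that $f_-\le1+o(1)$. Since $\mu_-(|f-f_-|)\to0$, we conclude that $q\le1+o(1)$ in $\mu_-$-probability. ∎

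### 6.3 Proof of Corollary 2.2

The initial values $\bar\varphi(0)$ are tight by Lemma 5.1. By the Lyons–Zheng decomposition [26], the increments of the stationary process $\bar\varphi$ are averages of the increments of a forward and a backward Brownian motion. Both have variance $2\varepsilon L^{-3}$ per unit time, independently of $N$. This gives tightness of the processes.

The event $\{\tau\le s\}$ says that the maximum of $\bar\varphi$ over $[0,s]$ is at least $b$. This event is closed, and it contains the open event that the maximum exceeds $b'$, for any $b'\in(b,1)$. Theorem 2.1 applies to both thresholds, uniformly in $N$. Moreover, $\mu(|\bar\varphi|\le\frac12)\to0$ uniformly in $N$, so the boundary of the conditioning event is negligible. Since $T/T_\infty\to1$ as $N\to\infty$, the claim follows from the portmanteau theorem. ∎
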